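\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Di}{\mathcal D}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{\hfill Q.E.D.\vspace{.1in}}
\newcommand{\step}[1]{\vspace{.05in}\noindent{\it #1}}
\keywords{Minimal surfaces, Morse index, genus, compactness, bubble.}

\begin{document}

\title[Area, index and genus in the four-sphere]
{Minimal surfaces of bounded area and index in the four-sphere---Compactness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we prove that the genus of a closed oriented minimal surface immersed in the round sphere $S^4$ is bounded in terms of its area and its Morse index. It follows that a sequence of such surfaces with bounded area and index has a subsequence which converges, smoothly away from finitely many points, to a closed branched minimal surface.
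\end{abstract}

\maketitle

{\bf Mathematics Subject Classification (2020):} 53C42 (primary), 53A10, 58E12 (secondary).

\section{Introduction}

Let $\Sigma$ be a closed oriented surface minimally immersed in the unit sphere $S^4$, with second fundamental form $\mathbf A$. The second variation of area along a normal field $s$ is
\begin{equation}\label{e1}
Q(s)=\int_\Sigma |\nabla^\perp s|^2-|\langle \mathbf A,s\rangle|^2-2|s|^2 .
\end{equation}
The {\em Morse index} $Ind(\Sigma)$ is the number of negative eigenvalues of $Q$. We say that $\Sigma$ is {\em stable} in an open set if $Q\geq0$ on the fields supported there.

Ejiri and Micallef \cite{EM} bounded the index from above by the area and the genus, in any codimension. In codimension one the converse is well understood. Savo \cite{Sa} proved that $Ind(\Sigma)\geq g/2+4$ for surfaces of genus $g\geq1$ in $S^3$. In any closed three-manifold, area and index bound the genus of an embedded minimal surface (\cite{Sh}, \cite{BS}, \cite{CKM}, \cite{So}). The latter results rest on the flatness of complete stable surfaces in $\R^3$. This fails in codimension two, since holomorphic curves in $\C^2$ are stable and can have any genus.

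In $S^4$, Montiel and Urbano \cite{MU} computed the index of superminimal surfaces, and it grows with the genus. For general minimal surfaces, \cite{KW}, \cite{BK} and \cite{CLW} study the lowest values of the index. As far as we know, it has remained open whether the genus can tend to infinity while the area and the index stay bounded. We show that it cannot.

\vspace{.1in}
\noindent\textbf{Main Theorem}
{\em For all $\Lambda$ and $I$ there is a constant $C(\Lambda,I)$ such that every closed connected oriented minimal surface $\Sigma$ immersed in $S^4$ with
\begin{equation}\label{e2}
Area(\Sigma)\leq\Lambda,\qquad Ind(\Sigma)\leq I
\end{equation}
satisfies $g(\Sigma)+\int_\Sigma|\mathbf A|^2\leq C(\Lambda,I)$.

Furthermore, any sequence satisfying (\ref{e2}) has a subsequence which converges, smoothly outside a finite set $\mathcal S$ and possibly with multiplicity, to a closed branched minimal surface. At all but at most $I$ points of $\mathcal S$, each component of each bubble is a holomorphic curve for some orthogonal complex structure on $\R^4$.}
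\vspace{.1in}

The proof is by contradiction and does not give an explicit constant. It has two parts.

First we bound the total curvature in a ball where $\Sigma$ is stable. By Micallef's theorem (\cite{M1}, \cite{M2}) each bubble there is holomorphic. We show that bubbles which are connected to each other are holomorphic for the {\em same} complex structure. For this we extend to normal fields with poles the duality argument and the position vector fields of Li, Wu and Zhou \cite{LWZ}. Each handle then gives a small eigenvalue of a weighted Dirac operator, and the index bounds the number of such eigenvalues. The relation between $Q$ and the Dirac operator comes from Carlotto, Li and Wang \cite{CLW}, and the weights correspond to those in \cite{LWZ}.

Handles could still appear at unboundedly many scales around the points where the index concentrates. To exclude this we follow the growth rates of the distances between the sheets. The tools are Almgren's frequency function and a simple form of his center manifold (cf.\ \cite{Ch}, \cite{DSS}), together with three-annulus arguments (cf.\ \cite{AA}). When the growth is logarithmic, the sheets behave like colliding particles, and we need a bound on the number of collisions (cf.\ \cite{BFK}).

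Section 2 contains the preliminaries. In Section 3 we study stable limits, and in Section 4 we bound the total curvature in stable balls. Section 5 deals with necks, and Section 6 contains the proof of the main theorem. The monotonicity identities and a unique continuation theorem are proved in the appendix.

\section{Small Energy Regularity and Clusters}

Throughout, $\Sigma_k$ is a sequence as in the main theorem. By the monotonicity formula its area ratios are bounded by an integer $m=m(\Lambda)$. We pass to subsequences without comment. We write $a\lesssim b$ for $a=O(b)$, $a\ll b$ for $a=o(b)$ as $k\to\infty$, and $a\approx b$ if $a\lesssim b\lesssim a$.

A {\em window} is a sequence $(y_k,r_k)$ with $y_k\in S^4$ and $r_k\to0$. In a window we use stereographic coordinates centered at $y_k$ and dilated by $1/r_k$, so that the metric is $(1+r_k^2|x|^2/4)^{-2}|dx|^2$. The Euclidean Gauss map has two components $g_\pm:\Sigma_k\to\C P^1$, and $|\db g_\pm|\lesssim r_k^2$ on bounded sets. A surface in $\R^4$ is holomorphic for an orthogonal complex structure exactly when one of $g_\pm$ is constant.

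Put $L_\pm=g_\pm^*\mathcal O(1)$, and let $\sigma_\pm=(1,g_\pm)$ be the usual frame of $L_\pm^{-1}$. The canonical and normal bundles satisfy
$$T^*=L_+L_-,\qquad N=T^*L_-^{-2},\qquad \bar N=T^*L_+^{-2}.$$
Define $e_\pm\geq0$ by $|\mathbf A|^2=2(e_++e_-)$ and $K^\perp=e_+-e_-$. By the Bochner formula, the Hermitian form $q(s)=\frac12(Q(s)+Q(is))$ is
\begin{equation}\label{e3}
q(s)=\int 4|\db s|^2-2(e_-+r_k^2)|s|^2=\int4|\db\bar s|^2-2(e_++r_k^2)|s|^2,
\end{equation}
where $\db=\frac12(\nabla_1+i\nabla_2)$. Reversing the orientation of $S^4$ exchanges the two signs.

The next theorem is standard (\cite{An}, \cite{CS}, \cite{Wh}).

\begin{theorem}\label{small}
There is $\varepsilon_0>0$ such that $\int_{\Sigma\cap B_r}|\mathbf A|^2\leq\varepsilon_0$ implies $r|\mathbf A|\leq C$ in $B_{r/2}$. If the area and total curvature of $\Sigma_k$ are locally bounded in an open subset of $S^4$ or of a window, then a subsequence converges there, smoothly outside a discrete set, to a proper branched minimal immersion of a Riemann surface $X$.
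\end{theorem}

The surface $X$ may be disconnected and may cover its image. Let $y$ be a point of the discrete set and let $\rho$ be small. A {\em cluster} is a sequence of components $U_k$ of $\Sigma_k\cap B_\rho(y)$ on which $\max|\mathbf A|\to\infty$. The boundary circles of $U_k$ converge to the boundaries of discs in $X$, whose centers are the {\em points} of the cluster. We say that the cluster {\em joins} the sheets which lie in $U_k$. By Allard's theorem there are at least two of them. Every branch point of $X$ is a point of a cluster.

\begin{lemma}\label{open}
Let $U$ be a compact piece of $\Sigma_k$ in a ball of radius $\rho\lesssim1$ of a window, and let $F:U\to\C$ satisfy $|\db F|\leq\eta$. If $F(\partial U)$ lies in a finite union $E$ of disjoint closed discs, then $dist(F,E)\leq C(m)\eta\rho$ on $U$.
\end{lemma}

\pf Put $u=dist(F,E)$ and $V(\lambda)=Area\{u>\lambda\}$. The degree of $F$ vanishes outside $E$, so $|\partial F|^2-|\db F|^2$ has integral zero over $\{u>\lambda\}$. The Michael--Simon inequality and the coarea formula give
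$$\int_\lambda^\infty V^{1/2}\lesssim\int_{\{u>\lambda\}}|\nabla u|\lesssim\eta V(\lambda).$$
The left side $y(\lambda)$ therefore satisfies $y\lesssim\eta(y')^2$. It vanishes for some $\lambda\lesssim\sqrt{\eta y(0)}\lesssim\eta\rho$.
\epf

We call a cluster {\em positive} if $g_-(U_k)$ stays in a fixed hemisphere, and {\em negative} if $g_+(U_k)$ does. By Lemma \ref{open} and the connectedness of $U_k$, the oscillation of $g_-$ on a positive cluster tends to zero as $k\to\infty$ and then $\rho\to0$. In particular $g_-$ has the same value at all its points, and we normalize this value to be $0$ when we use $\sigma_-$. No cluster is both positive and negative, since it would be a graph with small gradient.

\section{Holomorphicity of Stable Limits}

The aim of this section is the following theorem.

\begin{theorem}\label{pure}
Suppose that in a window $\Sigma_k$ is stable in balls exhausting $\R^4$, has locally bounded total curvature, and has only positive and negative clusters. Identify the points of each cluster in the limit $X$. Then along each connected component of the resulting space, one of the Gauss maps of $\Sigma_k$ converges locally uniformly to a constant.
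\end{theorem}

We keep these hypotheses until the theorem is proved. A meromorphic $1$-form near the points of a cluster is {\em admissible} if it has at most simple poles at these points and its residues add up to zero.

\begin{lemma}\label{forms}
Away from the points of the cluster, every admissible form is the smooth limit of holomorphic forms $\alpha_k$ on $U_k$.
\end{lemma}

\pf Let $\zeta$ be a coordinate on one of the limit discs. Then $U_k$ contains annuli $\{\epsilon_k<|\zeta_k|<1\}$ with $\epsilon_k\to0$ and holomorphic coordinates $\zeta_k\to\zeta$.

Suppose first that the form is $dF$ on one disc, with $F$ holomorphic and $F(0)=0$, and is zero on the others. Cut off $F(\zeta_k)$ on $\epsilon_k<|\zeta_k|<2\epsilon_k$ and extend it by zero to a function $F_k$. Let $\tilde F_k$ be harmonic on $U_k$ with the same boundary values. Then $\|d(F_k-\tilde F_k)\|_2\lesssim\|\db F_k\|_2\to0$, and we take $\alpha_k=\partial\tilde F_k$.

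It remains to obtain $d\zeta/\zeta$ on one disc and $-d\zeta/\zeta$ on another. Close up $U_k$ by adding the discs $\{1\leq|\zeta_k|\leq\infty\}$. Let $G_k$ be harmonic, with singularities $\log|\zeta_k|$ and $-\log|\zeta_k|$ at the two chosen points at infinity. Its flux through each level set is $2\pi$. Hence a local primitive of $\alpha_k=2\partial G_k$ covers area at most $2\pi$ in any vertical strip of width one. Bloch's theorem gives $|\alpha_k|\lesssim|d\zeta_k/\zeta_k|$ for $|\zeta_k|>2\epsilon_k$. So each limit is a multiple of $d\zeta/\zeta$, and the multiple is determined by the residue at infinity.
\epf

A {\em negative field} is a section $V$ of $\bar N$ over $X$ which is locally Lipschitz in conformal coordinates, except that near a negative cluster we may add to it $\alpha\sigma_+^2$ with $\alpha$ admissible. We put $q(V)=\int4|\db V|^2-2e_+|V|^2$.

Let $Z$ be a union of components of $X$ on each of which $g_-$ is constant. On $Z$ we regard $V$ as a vector field of type $(1,0)$. If the metric is $\lambda^2|d\zeta|^2$, we set $\dv V=\lambda^{-2}\partial_\zeta(\lambda^2V^\zeta)$. We call $V$ {\em null on $Z$} if there are compactly supported negative fields $V_j$ with $q(V_j)\to0$ which eventually agree with $V$ on each compact subset of $Z$.

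\begin{lemma}\label{dual}
(a) If $V$ is a compactly supported negative field, then $q(V)\geq0$. In particular $\int e_+|V|^2<\infty$. There is a function $u$ on $Z$, holomorphic away from the negative clusters, with $\|u-\dv V\|^2_{L^2(Z)}\leq Cq(V)$.

(b) If $V$ is null on $Z$, then $\dv V$ is holomorphic on $Z$ away from the negative clusters. It takes the same value at any two points of $Z$ in the same positive cluster.
\end{lemma}

\pf Let $s$ be a compactly supported section of $N$ which vanishes near the negative clusters, equals $\alpha\sigma_-^2$ with $\alpha$ admissible near the positive ones, and is smooth elsewhere. Transplant it to $\Sigma_k$, using $s_k=\alpha_k\sigma_-^2$ in the positive clusters. There $|\db s_k|\lesssim r_k^2|s_k|$, so the first integrand in (\ref{e3}) is nonpositive. Hence $\limsup q(s_k)\leq q(s):=\int4|\db s|^2-2e_-|s|^2$.

The same applies to a negative field $V$ whose Lipschitz part vanishes near all clusters. The supports of $s$ and $V$ meet only where the convergence is smooth. Stability thus gives $q(V)\geq0$ and $|q(s,\bar V)|^2\leq q(s)q(V)$.

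Now take $s=\alpha\sigma_-^2$, where $\alpha$ is a $(1,0)$-form supported in $Z$. Since $e_-=0$ on $Z$, the inequality reads
\begin{equation}\label{e4}
\Big|\int_Z\dv V\,d\alpha\Big|^2\leq Cq(V)\int_Z|d\alpha|^2 .
\end{equation}
Logarithmic cutoffs of the Lipschitz part extend this, and $q(V)\geq0$, to all compactly supported negative fields. By the Riesz theorem there is $u$ with the stated bound such that $\int u\,d\alpha=0$ for all these $\alpha$. In case (b) we may take $u=\dv V$. Thus $u$ is holomorphic away from the clusters. At a positive cluster the residues of $u\alpha$ add up to zero for every admissible $\alpha$ supported in $Z$, which gives the remaining assertions.
\epf

\noindent\textbf{Proof of Theorem \ref{pure}:} Each component of $X$ is complete, has quadratic area growth, and is stable by logarithmic cutoffs. Micallef (\cite{M1}, \cite{M2}) proved that a complete oriented parabolic stable branched minimal surface in $\R^4$ is holomorphic. So one of $g_\pm$ is constant on each component.

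\step{Step 1. If $g_-$ is constant on a component $Z$ which has a branch point $p$ in a negative cluster, then $Z$ is flat.}

Choose complex coordinates $(z,w)$ centered at $p$ in which $Z$ is holomorphic and $g=dw/dz$ vanishes at $p$. As in \cite{LWZ}, consider the tangential parts of $(z,w)$ and $(-\bar w,\bar z)$,
$$V_1=\frac{z+w\bar g}{1+|g|^2}\,\partial_z,\qquad V_2=\frac{\bar z\bar g-\bar w}{1+|g|^2}\,\partial_z .$$
Direct computation gives $\dv V_1=1$, $\dv V_2=0$, and
$$\textstyle\sum|V_i|^2=|x|^2,\qquad\sum\langle\db V_i,V_i\rangle=0,\qquad 4\sum|\db V_i|^2=2e_+|x|^2 .$$
Therefore, for a function $f$,
\begin{equation}\label{e5}
q(fV_1)+q(fV_2)=4\int|x|^2|\db f|^2 .
\end{equation}

At a point of multiplicity $d$ in a negative cluster, a negative field may have a pole of order $d-1$. So $\int e_+|V|^2<\infty$ forces $g_+$ to be constant there up to $O(\zeta^d)$.

Apply Lemma \ref{dual}(a) to a field equal to $\zeta^{-1}\partial_z$ near $p$, where $z=\zeta^d$. We get a meromorphic function $u$, square integrable away from $p$, such that $u\,dz-d(\zeta^{-1})$ is holomorphic at $p$. The fields $uV_1-uz\partial_z$ and $uV_2$ are Lipschitz at $p$, since $g=O(\zeta^2)$. At the other points of negative clusters $u$ has poles of order at most $d-1$, and the $V_i$ have constant coefficients up to $O(|\zeta|^d)$. Hence $uV_1$ and $uV_2$ are negative fields.

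Cut them off on $R<|x|<2R$. The right side of (\ref{e5}) is then at most $C\int_{|x|>R}|u|^2$, so both fields are null. Lemma \ref{dual}(b) gives $0=\db\dv(uV_i)=\partial u\cdot\db V_i$. As $u$ is not constant, $e_+=0$.

\step{Step 2. A flat component $Z$ cannot have branch points in clusters of both signs.}

Here $z:Z\to\C$ is a branched covering of finite degree. Let $\mathcal F_\pm$ be the space of meromorphic functions $f$ on $Z$ with $f/(1+|z|)\in L^2$ and with poles only at clusters of sign $\pm$. For a regular value $\xi$, let $E_\pm(\xi)$ be the space of their restrictions to the fiber $z^{-1}(\xi)$.

If $f_\pm\in\mathcal F_\pm$, then the sum of $f_+f_-$ over the fibers is an entire function which is integrable against $(1+|z|)^{-2}$. So it vanishes. Thus $E_+(\xi)$ and $E_-(\xi)$ are orthogonal for the standard bilinear form.

Let $f\in\mathcal F_-$. The field $f\partial_z$ is null, so $\partial_zf$ is holomorphic away from the negative clusters. Let $\mu(z)$ be smooth, and equal to $(z-\xi)^{-1}$ outside a small disc of regular values around $\xi$. Apply Lemma \ref{dual}(a) to cutoffs of $\mu f\partial_z$ and take a weak limit. We obtain $u$, holomorphic away from the negative clusters, with $u-\mu\partial_zf\in L^2$. Then $\partial_zf-(z-\xi)u$ lies in $\mathcal F_-$ and equals $\partial_zf$ on $z^{-1}(\xi)$.

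So $E_-$ is closed under differentiation. It is therefore locally constant where its dimension is maximal. By analytic continuation, all $f\in\mathcal F_-$ take values in one parallel subbundle over the regular values, which we again call $E_-$. The same holds for $E_+$.

Let $p$ be a branch point in a negative cluster, with $z=\zeta^d$, and let $0<j<d$. Lemma \ref{dual}(a), applied to a field equal to $\zeta^{-j}\partial_z$ near $p$, gives $zu\in\mathcal F_-$ with $zu=-\frac jd\zeta^{-j}+O(\zeta)$. This function vanishes at the other points over $0$. Hence near $z=0$ the bundle $E_-$ contains all vectors with sum zero which are supported on the $d$ sheets at $p$. The same is true of $E_+$ at a branch point in a positive cluster. As $Z$ is connected, we can transport one set of sheets so that it meets the other. Then $E_+$ and $E_-$ are not orthogonal, a contradiction.

\vspace{.05in}
Call a component {\em positive} if $g_-$ is constant on it and all its branch points lie in positive clusters. Define {\em negative} components likewise. By Steps 1 and 2 every component is positive or negative, and it is both exactly when it is a plane.

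Let $p'$ be a point of a negative component. The Dirichlet Green function $G_R$ with pole $p'$ on $\{|x-x(p')|<R\}$ is at most $\log(R/|x-x(p')|)$, because this function is superharmonic. Cutting off $\partial G_R$ between the radii $R/4$ and $R/2$, we see:

$(*)$ {\em any residue at $p'$ can be supplied by a field on that component whose contribution to $q$ is $O(R^{-2})$.}

\step{Step 3. A positive component $Z$ which contains a point $p$ of a negative cluster is a plane.}

The point $p$ is unbranched, so the cluster has another point $p'$. Take a negative field with opposite residues at $p$ and $p'$, equal to $z^{-1}\partial_z$ near $p$. Again $g=O(z^2)$ at $p$, and Lemma \ref{dual}(a) gives $u=-z^{-2}+O(1)$.

If $p'$ lies on a positive component, form $uV_i$ on that component as well. The residues of $uV_1$ at $p$ and $p'$ are then opposite. Otherwise supply the residue at $p'$ by $(*)$. In both cases $uV_1$ and $uV_2$ are null on $Z$, so $Z$ is flat as in Step 1.

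By Lemma \ref{dual}(b), $\partial_z(zu)+u$ is now holomorphic on all of $Z$. It is square integrable by Caccioppoli's inequality, hence zero. So $u=-z^{-2}$ on all of $Z$. But $u$ has poles only at $p$ and possibly at $p'$, where the coefficient has the opposite sign. Thus $z^{-1}(0)=\{p\}$, and $Z$ is a plane.

\step{Step 4. A plane $Z$ cannot meet clusters of both signs.}

Otherwise let $z=0$ belong to a negative cluster with another point on a component $Z_-$, and let $p$ belong to a positive cluster with another point $p'$ on a component $Z_+$. By Step 3, $Z_\pm$ has sign $\pm$. Put $V=z^{-1}\partial_z$ on $Z$.

If $Z_-\neq Z_+$, put $V=0$ on $Z_+$ and use $(*)$ on $Z_-$. If $Z_-=Z_+$, this component has the same $g_\pm$ as $Z$ and meets it, so it is a second copy of the same plane, and we put $V=-z^{-1}\partial_z$ there. In both cases $V$ is null on $Z\cup Z_+$ and $\dv V(p)\neq\dv V(p')$. This contradicts Lemma \ref{dual}(b).

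\vspace{.05in}
By Steps 3 and 4, the components and clusters which are connected to each other all have one sign. The theorem follows from Lemma \ref{open}.
\epf

\begin{corollary}\label{sign}
A cluster in a ball of a window where $\Sigma_k$ is stable and has bounded total curvature is positive or negative.
\end{corollary}

\pf Call a closed ball {\em mixed} if both $g_+$ and $g_-$ have oscillation at least $1/10$ on some component of $\Sigma_k$ in it. If a cluster at $y$ has no sign, there are mixed balls shrinking to $y$. Among the mixed balls centered in a small fixed neighborhood of $y$, choose one whose radius is at most twice the infimum. It defines a new window, with centers tending to $y$. In this window no ball of radius less than $1/2$ is mixed, so all clusters have a sign. By Theorem \ref{pure} the unit ball is not mixed, a contradiction.
\epf

\section{Upper Bound for the Total Curvature in Stable Balls}

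Let $\R^5$ act on $\R^8$ by symmetric Clifford matrices, so that $v\cdot v=|v|^2$. At $x\in S^4$, let $S^\pm$ be the $\pm1$ eigenspaces of $x$. These are the spinor bundles, with the connection $\nabla$ obtained by projection. Along a minimal surface the operator $\Di=e_1\nabla_1+e_2\nabla_2$ exchanges $S^\pm$ and is skew-adjoint.

\begin{theorem}\label{dirac}
Let $b\in\R^5$, $c=\sqrt{1+|b|^2}$ and $W=c-\langle b,x\rangle$. On a closed minimal surface $\Sigma\subset S^4$, a real vector space of sections of $S^+$, or of $S^-$, satisfying
\begin{equation}\label{e6}
\int W|\Di\Psi|^2\leq\int W^{-1}|\Psi|^2
\end{equation}
has dimension at most $8\,Ind(\Sigma)$.
\end{theorem}

\pf Let $B$ be the positive square root of the matrix $c+b$, so that $B^{-2}=c-b$. For sections $\Psi^\pm$ of $S^\pm$ and a constant $\Phi\in\R^8$, define a field $V_\Phi$ tangent to $S^4$ by
$$\langle V_\Phi,v\rangle=\langle v\Psi^+,B\Phi\rangle+\langle v\Psi^-,B^{-1}\Phi\rangle .$$
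We claim that, summing over an orthonormal basis of $\R^8$,
\begin{align}\label{e7}
\sum_\Phi Q(V_\Phi^\perp)=\int\ &2W(|\Di\Psi^+|^2+|\Di\Psi^-|^2)-4\langle\Di\Psi^+,\Psi^-\rangle\\
&-4W(|\Psi^+|^2+|\Psi^-|^2).\nonumber
\end{align}

Let $\nu$ run over an orthonormal normal frame. For arrays $U_{i,v}$ put
$$F(U,U')=\sum_{i,\nu}\langle U_{i,\nu},U'_{i,\nu}\rangle+\sum_{i,j}\big(\langle U_{i,e_i},U'_{j,e_j}\rangle-\langle U_{i,e_j},U'_{j,e_i}\rangle\big).$$
The general second variation formula is $Q(V^\perp)=\int F(U,U)-2|V|^2+|V^\top|^2$, where $U_{i,v}=\langle\nabla_iV,v\rangle$. The ordinary derivative of $\Psi^\pm$ is $\nabla_i\Psi^\pm\pm\frac12e_i\Psi^\pm$. Hence
$$\langle\nabla_iV_\Phi,v\rangle=\sum_\pm\langle(T\Psi^\pm\mp\tfrac12S\Psi^\pm)_{i,v},B^{\pm1}\Phi\rangle,$$
where $(T\Psi)_{i,v}=v\nabla_i\Psi$ and $(S\Psi)_{i,v}=e_iv\Psi$. For $\xi\in T_xS^4$ the Clifford relations give
\begin{align*}
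F(T\Psi,T\Psi)&=2|\Di\Psi|^2,&F(S\Psi,S\Psi)&=8|\Psi|^2,\\
F(T\Psi,S\Psi')&=-2\langle\Di\Psi,\Psi'\rangle,&F(T\Psi,\xi S\Psi)&=2\langle\xi,\nabla|\Psi|^2\rangle .
\end{align*}
So each $\Psi=\Psi^\pm$ contributes the integrand
$$2W|\Di\Psi|^2+2(c+\langle b,x\rangle)|\Psi|^2+2\langle\nabla W,\nabla|\Psi|^2\rangle-6W|\Psi|^2,$$
and the cross term is $2\langle\Di\Psi^-,\Psi^+\rangle-2\langle\Di\Psi^+,\Psi^-\rangle$. Since $\Delta W=2\langle b,x\rangle$, integration by parts proves (\ref{e7}).

Let $\Psi_j$ be the orthonormal eigensections of the left side of (\ref{e6}) relative to the right side, with eigenvalues $\lambda_j^2\leq1$. Take $\Psi^+=\sum c_j\Psi_j\neq0$ and $\Psi^-=\sum_{\lambda_j>0}c_j\lambda_j^{-1}W\Di\Psi_j$. The first line of (\ref{e7}) equals $4\sum(\lambda_j^2-\lambda_j)c_j^2\leq0$, so the sum is negative. If there were more than $8\,Ind(\Sigma)$ of the $\Psi_j$, we could make all eight fields $V_\Phi^\perp$ orthogonal to the negative eigenspace of $Q$, a contradiction. The case of $S^-$ is symmetric.
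\epf

\begin{theorem}\label{curv}
There is $K=K(\Lambda,I)$ such that, if $\Sigma$ satisfies (\ref{e2}) and is stable in a ball $B_{2r}$ with $r\leq1$, then $\int_{\Sigma\cap B_r}|\mathbf A|^2\leq K$.
\end{theorem}

\pf Suppose that the integral tends to infinity along $\Sigma_k$, and fix a large $K_1$. Let $\rho_k(y)$ be the least radius for which the ball around $y$ carries total curvature $K_1$. Choose $y_k\in B_{2r}$ maximizing $dist(y,\partial B_{2r})/\rho_k(y)$. The maximum tends to infinity. So in the window $(y_k,\rho_k(y_k))$ the total curvature is locally bounded, and by Corollary \ref{sign} we can apply Theorem \ref{pure}.

Write $U(R)=\Sigma_k\cap B_R$ in this window. Ilmanen's local Gauss--Bonnet inequality (\cite{Il}, Theorem 3) gives
$$\int_{U(1)}|\mathbf A|^2\leq C(m)\big(1+g(U(2))\big).$$
Choose $\rho\in(2,3)$ so that the convergence is smooth near $\partial B_\rho$ and the limit is transverse to $\partial B_\rho$. If $K_1$ is large, the genus $g$ of $U(\rho)$ exceeds $8I$.

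The classes in $H^1(U(\rho);\R)$ with compactly supported representatives form a space of dimension $2g$. Fix a large $R$. For each such class, let $\omega$ be the closed form of least $L^2$ norm on $U(R)$ whose restriction represents it. Then $\omega$ is harmonic and depends linearly on the class. It is exact on a collar of $\partial U(\rho)$. Cutting off its primitive there and using the Poincar\'e inequality, we get a competitor supported in $U(\rho)$. Hence
$$\|\omega\|_{L^2(U(R))}\leq C_0\|\omega\|_{L^2(U(\rho))},$$
with $C_0$ independent of $k$ and $R$.

The spinor bundles contain $L_+$ and $L_-$ as eigenbundles of $e_1e_2$, and on these $|\Di\Psi|=2|\db\Psi|+O(r_k^2)|\Psi|$. On a component of $U(R)$ where $g_-$ converges to a constant, put
$$\Psi=\chi\,(\omega+i*\omega)\,\sigma_-\in\Gamma(L_+),$$
where $\chi$ is the logarithmic cutoff between the radii $\rho$ and $R$. On the other components use $\sigma_+$. Choose $b$ along $y_k$ so that $W=r_k(1+|x|^2/4+o(1))$. Then
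$$\int W|\Di\Psi|^2\leq CC_0^2\big((\log R)^{-2}+o(1)\big)\int W^{-1}|\Psi|^2 .$$
For large $R$ and $k$, Theorem \ref{dirac} gives $2g\leq16I$, a contradiction.
\epf

\section{Separation of the Sheets in a Neck}

Let $x$ be the stereographic coordinate centered at points $y_k$, and put $t=\log|x|$. Consider annuli $t^-\leq t\leq t^+$ with $t^+-t^-\to\infty$, and let $d(t)$ be the distance from $t$ to $\{t^-,t^+\}$. A window $(y_k,e^{t_k})$ is {\em interior} if $d(t_k)\to\infty$. We call the annuli a {\em neck} if $\Sigma_k$ is stable in the balls $B_{c|x|}(x)$ centered in them, for a fixed $c>0$, and if all subsequential limits in interior windows are cones.

By Theorems \ref{curv} and \ref{small}, such a cone is a union of planes, and the convergence is smooth outside a discrete subset of $\R^4\setminus\{0\}$. By Corollary \ref{sign}, the planes joined by a cluster are complex lines for one complex structure. They have a common nonzero point, so they coincide.

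To {\em move an end} of a neck is to shorten the neck by a bounded length. An estimate which holds in every interior window along every subsequence holds uniformly, for large $k$, once the ends have been moved. This follows at once by contradiction, and we use it repeatedly.

A {\em slab} is a set $\{|t-t_0|\leq1\}$. After moving the ends we can choose balls, called {\em holes}, with the following properties.
\begin{itemize}
\item Their radii are small fractions of $|x|$, bounded below, and boundedly many of them meet any slab. Their tenfold dilates are disjoint.
\item Outside the concentric balls of one tenth the radius, $\Sigma_k$ consists of sheets which are as close as we wish to planes through the origin, in scale invariant norms.
\item On each component of $\Sigma_k$ in a dilated hole, one of $g_\pm$ has small oscillation.
\end{itemize}

Fix a small $c_0$. A {\em pair} consists of distinct points $p,p'\in\Sigma_k$, with $p$ outside the holes, such that $h=x(p')-x(p)$ is normal at $p$, $|h|\leq c_0|x|$, and the oriented tangent planes are $c_0$-close. In the cylindrical metric $|dx|^2/|x|^2$ we have
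\begin{equation}\label{e8}
|\Delta h|\leq C(|h|+|\nabla h|),
\end{equation}
and $C\to0$ in interior windows.

A {\em strand} is a component of the set of pairs over a slab on which $|h|\leq c_0^2e^t$. Its {\em size} is $\sup|h|$. A strand covers a planar annulus with holes a certain number of times. We list the sizes of the strands over the slab at $t$ with these multiplicities,
$$a_1(t)\leq a_2(t)\leq\cdots .$$
There are at most $m^2$ of them, and we put $a_n(t)=c_0^2e^t$ for all larger $n$. In an interior window each strand extends over the whole limit plane, minus the origin and the holes.

A {\em family} is an equivalence relation on the sheets, given by a union of strands depending continuously on the slab, such that sheets which are connected inside a hole are related. Its {\em order} is the number of its strands with multiplicity. Its {\em width} $a(t)$ is their largest size.

\begin{lemma}\label{disc}
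Rescale a part $U$ of a neck so that it lies over the unit disc of a plane. Suppose that near its boundary $U$ consists of nearly flat graphs at mutual distance at most $a$, and that one of $g_\pm$ has small oscillation on each component.

(a) There is a nearly flat minimal disc $M$ such that the normal displacement $w$ from $M$ satisfies $|w|\lesssim a$. Over any smaller disc $\int|\nabla w|^2\lesssim a^2$, and on each component one of $g_\pm$ is within $Ca$ of the same Gauss map of $M$.

(b) Suppose that $a\to0$, that $M$ converges to a flat disc, and that $U$ converges as in Theorem \ref{small}. Then $w/a$ converges to a bounded harmonic function $f$ on $X$. At the points of a positive cluster, $f$ and $\partial_z\bar f$ are continuous and each takes a single value. The same holds for $f$ and $\partial_zf$ at a negative cluster.
\end{lemma}

\pf Let $M$ be the minimal graph spanning the average of the boundary sheets. Let $\epsilon$ be a small bound for its curvature and for the deviation of the metric from the flat one. Subtracting the equations of $U$ and $M$, we see that the vertical displacement $\tilde w$ satisfies $|\Delta\tilde w|\lesssim\epsilon(|\tilde w|+|\nabla\tilde w|)$ on $U$. Thus $\Delta|\tilde w|^2\geq|\nabla\tilde w|^2-C\epsilon|\tilde w|^2$. The maximum principle, with the barrier $|x|^2$, and integration against a cutoff give the bounds for $w$.

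Suppose that $g_-$ has small oscillation on a component. The tangent planes define a section $j$ of the twistor bundle corresponding to $g_-$, and minimality means that $\nabla j$ is complex linear \cite{ES}. Extend the section $j_M$ of $M$ by parallel transport along normal geodesics. Let $G$ be the stereographic coordinate of $j$ centered at $j_M$. At points of $M$, both $\nabla j_M$ and $dw$ are complex linear for the complex structure $j_M$ on the whole ambient tangent space. Therefore on $U$
$$|\db G|\lesssim\epsilon(|G|+|w|),\qquad|\db w|\lesssim|G|+|w| .$$
On a circle near the boundary $|G|\lesssim a$, by interior estimates. Lemma \ref{open} gives $\sup|G|\lesssim a+\epsilon\sup|G|$, which proves (a).

For (b), apply Lemma \ref{open} to $G/a$ and to $w/a$ in a ball of radius $\rho$ around the cluster, and let $\rho\to0$. The limit of $G/a$ is a constant multiple of $\partial_z\bar f$.
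\epf

Put $\mathcal K=\frac1{m!}\mathbb Z$. Suppose that in an interior window a family has width $O(a)$ on each slab, where $a\ll e^{t_k}$. Then $h/a$ converges to a multivalued harmonic function $f$. With $z=e^{s+i\theta}$ and sums over all related pairs, put
$$P(s)=\sum\int|f|^2d\theta,\qquad\mathfrak c=\sum\int(|f_s|^2-|f_\theta|^2)\,d\theta .$$

\begin{lemma}\label{liou}
(a) $\mathfrak c$ is constant.

(b) Suppose that $P\lesssim e^{2\kappa_1s}$ for $s\leq0$ and $P\lesssim e^{2\kappa_2s}$ for $s\geq0$, where $0\leq\kappa_2-\kappa_1<1/m!$. If $\mathfrak c\leq0$ or $0\notin[\kappa_1,\kappa_2]$, then $f$ is zero or homogeneous of a degree in $\mathcal K\cap[\kappa_1,\kappa_2]$.

(c) If $f$ is homogeneous, it vanishes identically on pairs joined by a cluster.
\end{lemma}

\pf Near a concentration point, Lemma \ref{disc} gives $f=f_j-f_i$ on each class of $n$ sheets. The Hopf differential is
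$$\sum\partial_zf\,\partial_z\bar f=2n\sum\partial_zf_i\,\partial_z\bar f_i-2\sum\partial_zf_i\sum\partial_z\bar f_j .$$
Each derivative is $o(1/dist)$, and for each $i$ one of $\partial_zf_i$, $\partial_z\bar f_i$ is bounded. So the three sums on the right have removable singularities, and (a) follows from Cauchy's theorem.

We have $P''=2\sum\int|\nabla f|^2d\theta$. Therefore
$$(\log P)''=\frac4P\sum\int\Big|f_s-\frac{P'}{2P}f\Big|^2d\theta-\frac{2\mathfrak c}P .$$
If $0\notin[\kappa_1,\kappa_2]$, then $P\to0$ at one end, which forces $\mathfrak c=0$. So in (b) the function $\log P$ is convex, and it is linear only if $f$ is homogeneous. The degree of a homogeneous $f$ lies in $\mathcal K$. By a diagonal argument, normalized translates of $f$ converge as $s\to\pm\infty$ to limits of the same kind for which $\log P$ is linear. Hence both asymptotic slopes of $\frac12\log P$ lie in $\mathcal K\cap[\kappa_1,\kappa_2]$. They are therefore equal, which proves (b).

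In (c), locally $f=Az^\kappa+B\bar z^\kappa$. By Lemma \ref{disc}(b), $f$ and one of $\partial_zf$, $\partial_{\bar z}f$ vanish at the cluster. So $f=0$.
\epf

Lemma \ref{liou} leaves out the case of logarithmic growth, which we treat next. A positive function $b$ has {\em rate in} $[\kappa_1,\kappa_2]$ if
$$e^{\kappa_1(t'-t)}\lesssim b(t')/b(t)\lesssim e^{\kappa_2(t'-t)}\quad\text{for }t<t'.$$
Fix $\gamma=\gamma(m)>0$ much smaller than $1/m!$ and than the constant $c_*$ of Theorem \ref{mono}.

\begin{lemma}\label{log}
Suppose that a neck carries a family of width $a$, that $0\leq\ell\lesssim e^{t^-}$, and that $b=\max(a,\ell)$ has rate in $[-\gamma,\gamma]$. Then, apart from intervals of bounded total length, the neck is a union of boundedly many subnecks, on each of which one of the following holds.

(i) $a\lesssim\ell$.

(ii) There is a subfamily of smaller order such that $|h|\approx b$ on the omitted pairs. Moreover, in every interior window $h/b$ has a locally constant limit on the whole family.
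\end{lemma}

\pf The ratio $ae^{-t}$ decays exponentially away from $t^-$. So after moving the ends we can apply Theorem \ref{mono} with a fixed $\rho$. We use its notation, write $t$ for $s$, and mollify $P,D,R$ at unit scale. Put $E=e^{-3\gamma d}b^2$. Up to a constant factor, $E$ decreases exponentially from both ends towards the middle. The theorem gives a constant $\mathfrak c$ with
\begin{equation}\label{e9}
P''=2D,\qquad 2R-D=\mathfrak c,\qquad (P')^2/4P\leq R\leq D,
\end{equation}
up to errors which are $O(E)$, and $o(E)$ as $d\to\infty$. We use the third relation only where $P\approx b^2$. Put $v^2=\max(\mathfrak c,0)+E$. We claim that
\begin{equation}\label{e10}
|\nabla w|\lesssim v\ \text{ outside the holes},\qquad D\lesssim v^2 .
\end{equation}

By Lemma \ref{disc}(b), the distance between sheets connected in a hole is bounded by a multiple of $\sqrt E$ plus the supremum of $|\nabla w|$ around the hole. Otherwise we would get a locally constant $f$ with two values on a cluster. So by Lemma \ref{disc}(a) it is enough to prove the first estimate.

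If it fails, the maximum of $|\nabla w|/v$ is attained in an interior window. Let $\beta$ be the value of $|\nabla w|$ there. Then $\nabla w/\beta$ has a nonzero limit which grows at most like $e^{3\gamma|s|}$. The sheets at mutual distance $O(\beta)$ form a family in this window. The average of each of its classes is harmonic across the holes, so its gradient is constant and radial. By Lemma \ref{liou}(b), the differences within a class either are constant or have a positive constant $\mathfrak c$. Adding these contributions gives $\lim\mathfrak c/\beta^2>0$. This contradicts $v\ll\beta$, and (\ref{e10}) is proved.

Let $\theta$ be a small constant. On an interval of length at least one with $\int v/b\leq\theta$, each $h$ changes by $O(\theta b)$. If $a\leq\ell$ at some point of the interval, then (i) holds. Otherwise the pigeonhole principle gives a gap among the boundedly many values of $|h|/b$ at one point. The gap persists and defines a subfamily. Since $v/b\to0$ in interior windows, (ii) holds. We may therefore discard boundedly many intervals on which $\int v/b$ is bounded.

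As $\int\sqrt E/b\lesssim1$, we are left with the case $\mathfrak c>0$ and one interval on which $E\lesssim\theta^2\mathfrak c$. There (\ref{e9}) and (\ref{e10}) give $(1-C\theta)\mathfrak c\leq D\lesssim\mathfrak c$. Hence $P\gtrsim\mathfrak c(t-t_0)^2$, where $t_0$ is the minimum point of $P$. So $\int v/b$ is bounded on any interval where $P+\ell^2$ changes by a bounded factor. Consider the side $t>t_0$, with end point $t_2$; the other side is treated in the same way. We may restrict attention to the range
\begin{equation}\label{e11}
\theta^{-2}(P(t_0)+\ell^2+\mathfrak c)\leq P\leq\theta P(t_2).
\end{equation}
The function $y=(P')^2/4P$ satisfies $0\leq y\lesssim\mathfrak c$. By (\ref{e9}), $D\geq\max(\mathfrak c,2y-\mathfrak c)-C\theta\mathfrak c$, and so
$$\frac{dy}{d\log P}\geq D-y-C\theta\mathfrak c\geq|y-\mathfrak c|-C\theta\mathfrak c .$$
Integrating forwards and backwards, we get $|y-\mathfrak c|\lesssim\theta\mathfrak c$ in the range (\ref{e11}). Thus $(\sqrt P)'=(1+O(\theta))\sqrt{\mathfrak c}$ there.

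Let $t_1$ be the first point of this range. There $w/\sqrt P$ is nearly constant on each sheet. By the pigeonhole principle we can divide the classes into smaller ones, of diameter at most $\sigma\sqrt P$ and at mutual distance at least $\sigma'\sqrt P$. Here $\sqrt\sigma/\sigma'$ is as small as we wish, and $\theta\leq\sigma$ if $\theta$ was chosen small enough.

Let $\nu$ be constant on each new class, of unit $L^2$ norm on circles, and within $O(\sigma)$ of $w(t_1)/\sqrt{P(t_1)}$. Put $L(t)=\sum\int\langle w,\nu\rangle d\theta$. At $t_1$ we have $L\geq(1-C\sigma)\sqrt P$ and $L'\geq(1-C\sigma)\sqrt{\mathfrak c}$. As long as the new classes stay apart, no hole connects them, by the remark following (\ref{e10}). Then $L'$ changes by $O(\theta\sqrt{\mathfrak c})$, by (\ref{a4}), and hence $L\geq(1-C\sigma)\sqrt P$. This says that $w/\sqrt P$ stays within $O(\sqrt\sigma)$ of $\nu$. By continuity the new classes stay apart on the whole range (\ref{e11}), and (ii) holds.
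\epf

\section{Compactness of Minimal Surfaces of Bounded Area and Index}

\noindent\textbf{Proof of the Main Theorem:} By the Gauss equation, $\int|\mathbf A|^2=2Area(\Sigma)+8\pi(g-1)$. So for the first assertion it is enough to find a subsequence of $\Sigma_k$ with bounded genus.

If two points of $\Sigma_k$ have neighborhoods with the same oriented image, then by analyticity $\Sigma_k$ covers another oriented minimal surface. That surface satisfies (\ref{e2}), and the degree is at most $\Lambda/4\pi$. We may thus assume that this does not happen.

\step{Step 1. Nodes and necks.}

Let $r(y)\leq1$ be the largest radius of a ball around $y$ in which $\Sigma_k$ is stable (cf.\ \cite{So}). Choose points $y^1,y^2,\dots$ successively, each minimizing $r$ among the points where $r<1$ and $B_{2r(y)}(y)$ is disjoint from the balls already chosen. There are at most $I$ of them, and
\begin{equation}\label{e12}
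r(y)\geq\min\Big\{1,\ \tfrac15\min_i\big(dist(y,y^i)+r(y^i)\big)\Big\}.
\end{equation}

As {\em nodes} we take $S^4$ itself and those of the sequences $(y^i,r(y^i))$ and $(y^i,dist(y^i,y^j))$ which are windows. We identify windows with comparable radii at comparable distance. The nodes form a finite tree under inclusion, with a long annulus between each node and each of its children.

In an interior window of such an annulus, the limit has integer densities at $0$ and at $\infty$, since its tangent cones are unions of planes. If the limit is not a cone, these densities differ. By the monotonicity formula, after adding boundedly many such windows as nodes, all the annuli are necks.

The part of a node outside the necks is compact. By Theorem \ref{curv} it has bounded total curvature, and so it contains finitely many concentration points. Around each of them we repeat the construction, with $r(y)$ replaced by the largest radius carrying total curvature at most $\varepsilon_0$. This adds finitely many nodes, and finitely many {\em smooth} necks, that is, necks without holes.

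Now $S^4$ is a finite union of necks and of compact regions $\Omega$, one in each node, near which $\Sigma_k$ converges smoothly. We will modify this decomposition finitely many times, by moving ends and by making interior windows into nodes. Each time we add the smooth necks required by the newly exposed concentration points. We always place the ends away from the holes, and so that the estimates for a neck hold on a few slabs beyond its ends.

\step{Step 2. The floor $\ell$.}

Let $X$ be the limit over a region $\Omega$. The pairs of distinct points of $X$ whose neighborhoods have the same oriented image form a finite covering of $X$. On each of its components $\Gamma$ the separation $h$ of the two sheets of $\Sigma_k$ is defined. We call $\sup_\Gamma|h|$, measured in $S^4$, the size of $\Gamma$. In the interior of $\Omega$, $h/\sup_\Gamma|h|$ converges to a Jacobi field. We call $\Gamma$ {\em wild} if this field is zero.

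By unique continuation, if $\Gamma$ is not wild, then the suprema of $|h|$ on any two open subsets of $\Gamma$ are comparable. Also, a wild component stays wild when $\Omega$ is enlarged. Let $\ell=\ell_k$ be the largest size of a wild component in any node, with $\ell=0$ if there is none. Our modifications can only increase $\ell$.

\step{Step 3. Regular necks.}

We call a neck {\em $n$-regular} if the following hold in every interior window, along every subsequence.
\begin{itemize}
\item[(R1)] On each strand whose size is $\gg\ell$ and $\gtrsim a_{n+1}(t_k)$, the function $h$ divided by that size has a nonzero homogeneous limit. The degrees are uniformly bounded, and strands of comparable size have the same degree.
\item[(R2)] Two sheets joined by a cluster have separation $O(\ell)$ or $o(a_{n+1}(t_k))$.
\end{itemize}
For $n>0$ we also require:
\begin{itemize}
\item[(R3)] Either $\max(a_{n+1},\ell')$ has rate within $\gamma$ of a nonzero element of $\mathcal K$, for some $\ell'\leq\ell$; or the neck carries a family of order $n$ and width $\approx a_n$, and the strands of size $\approx a_{n+1}$ have degree zero.
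\end{itemize}
These properties pass to subnecks and survive an increase of $\ell$. Every neck is $m^2$-regular, because its limits are unions of planes and no cluster joins distinct planes. An $n$-regular neck on which $a_n\lesssim\ell$ is $0$-regular.

In Steps 4--6 we cut an $n$-regular neck with $n>0$ into finitely many necks, each $n'$-regular for some $n'<n$. Put $b=\max(a_n,\ell)$.

\step{Step 4. A three-annulus property.}

Let $\kappa\notin\mathcal K$. We claim that there is $T=T(\kappa)$ such that, for large $k$ and $d(t)\geq T$,
\begin{equation}\label{e13}
b(t)\leq\tfrac12\sup_{|s|\leq T}e^{-\kappa s}b(t+s).
\end{equation}
Otherwise there is an interior window in which $b(t_k+s)\leq2e^{\kappa s}b(t_k)$ for each fixed $s$. As $\kappa\neq0$, we have $a_n(t_k)\gg\ell$. If $a_n(t_k)\approx a_{n+1}(t_k)$, then (R1) gives $a_n(t_k+s)\gtrsim e^{\kappa's}a_n(t_k)$ for some $\kappa'\in\mathcal K$, which is impossible. So $a_n(t_k)\ll a_{n+1}(t_k)$. By (R1) and (R2), the $n$ smallest strands then form a family of width $a_n$ in the whole window. By Lemma \ref{disc} they have a nonzero limit, with $P\lesssim e^{2\kappa s}$. This contradicts Lemma \ref{liou}(b).

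By (\ref{e13}), the suprema of $e^{-\kappa t}b$ over consecutive intervals of length $T$ first decrease and then increase. Let $t_\kappa$ be the turning point.

\step{Step 5. The ends.}

Call the end $t^-$ {\em steep} if $t_\kappa-t^-\to\infty$ for arbitrarily negative $\kappa$. Call $t^+$ steep if $t^+-t_\kappa\to\infty$ for arbitrarily large $\kappa$. We show that after moving the ends neither is steep.

Let $s$ be the distance from a steep end, and regard $b$ as a function of $s$. Suppose first that, for some $s_0$, we have $b(s)\approx b(s_0)$ on each bounded interval of $[s_0,\infty)$. Then the limit of $b(s)/b(s_0)$ is positive and decays faster than any exponential. In particular $a_n(s)\gg\ell$. By (R1), $a_{n+1}$ decays at most exponentially, so $a_n/a_{n+1}$ is small for large $s$. By (R1) and (R2), the $n$ smallest strands form a family of width $a_n$ there. This contradicts Theorem \ref{uc}.

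Hence there are arbitrarily large $s,s'$, bounded as $k\to\infty$, with $b(s)\gg b(s')$. By Step 4 we may choose $s$ so that also $b(s'')\lesssim b(s)$ for all bounded $s''\geq s$. Move the end beyond $s$ and $s'$. Some strand which has size $\ll b(s)$ at $s'$ continues to a strand of size $\gtrsim b(s)$ at $s$. Its component is wild, so the new floor satisfies $\ell\gtrsim b(s)$. With this floor, $b\approx\ell$ at bounded distance from the new end, which is therefore not steep. Raising $\ell$ does not make the other end steep.

\step{Step 6. The inductive step.}

For the rest of this step we keep the present value of $\ell$ in the definition of $b$. As neither end is steep, only finitely many $\kappa$ in a progression of step $\gamma/2$ avoiding $\mathcal K$ are needed to bracket the rate of $b$. Make those of the points $t_\kappa$ which are interior into nodes. On each resulting neck, the local suprema of $b$ have rate in an interval $J$ of length $\gamma/2$. So does $b$ after moving the ends, since the limits in interior windows are nonzero and analytic, as in Step 4.

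Suppose that $0\notin J$. In an interior window we have $a_n\gg\ell$. Either $a_n\approx a_{n+1}$, or the $n$ smallest strands form a family. In the latter case their limit is homogeneous by Lemma \ref{liou}(b), and joined sheets have separation $o(a_n)$ by Lemma \ref{liou}(c). In both cases $J$ contains a nonzero element of $\mathcal K$, and the neck is $(n-1)$-regular.

Suppose that $0\in J$. Cut off the part where $e^t\lesssim\ell$, which is $0$-regular. In the first case of (R3), cut off also the end interval where $a_{n+1}\lesssim\ell$. On the rest, $b/a_{n+1}$ is bounded and has rate away from zero, so it tends to zero in interior windows. Thus in both cases of (R3) the remaining neck carries a family of order $n$ and width $\approx a_n$. Apply Lemma \ref{log}. The subnecks of type (i) are $0$-regular. By Lemma \ref{liou}(c), a subneck of type (ii) is $n'$-regular, where $n'<n$ is the order of the subfamily.

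\step{Step 7. Conclusion.}

Apply Steps 4--6 repeatedly, first to the necks which are not smooth and then to the smooth ones. Cutting a smooth neck exposes no concentration point, so the process stops. At the end all necks are $0$-regular. By (R1) we may also assume that each strand extends over the neighboring slabs with $|h|$ at most a constant times the sum of its size and $\ell$.

Suppose that $\ell\neq0$, and let $\Gamma$ be a wild component of size $\ell$ over a region $\Omega$. The boundary of $\Omega$ consists of ends of necks, so $|h|\lesssim\ell$ on the continuation of $\Gamma$ over a neighborhood of $\Omega$. By elliptic estimates $h/\ell$ converges uniformly on $\Gamma$. Its limit is then nonzero, a contradiction.

Hence $\ell=0$. Now (R2) with $n=0$ says that there is no cluster in any interior window. After moving the ends once more, $\Sigma_k$ meets each neck in at most $m$ annuli. The rest of $\Sigma_k$ has bounded total curvature, and its boundary converges smoothly. By the Gauss--Bonnet theorem the genus is bounded. This proves the first assertion.

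The convergence follows from Theorem \ref{small}. By (\ref{e12}), $\Sigma_k$ is stable near every point other than the limits of the $y^i$. The bubbles at such a point are stable and have quadratic area growth, so their components are holomorphic by Micallef's theorem.
\epf

\section{Appendix---Monotonicity Identities and Unique Continuation}

Here we derive the identities behind the frequency function for a thin family. The key point is that, by Lemma \ref{disc}, the projection to a center surface is almost conformal even inside the holes.

\begin{theorem}\label{mono}
There is $c_*=c_*(m)\in(0,\frac12)$ with the following property. Let $\eta,\rho$ be small. Suppose that a neck, whose sheets are $\eta$-close to planes outside the holes, carries a family of width $a(t)\leq\eta\rho^6e^{t-d(t)/2}$. Then there is a union $M$ of immersed annuli, with a conformal coordinate $\zeta=s+i\theta$ satisfying $|s-t|\lesssim\eta$, such that each class lies within $Ca$ of its own sheet of $M$, and the following holds.

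Let $w$ be the normal displacement from $M$, and regard $\zeta$ as a function on $\Sigma_k$. Choose a unit tangent vector $e_1$ with $\mu=\partial\zeta(e_1)\geq0$. Let $P,Y,R,D$ be the images under $s$ of the measures with densities $\mu^2|w|^2$, $\mu\langle w,\nabla_1w\rangle$, $|\nabla_1w|^2$, $|\nabla w|^2$. For $\chi(s)$ with compact support put
$$\mathcal E(\chi)=\int\eta e^{-c_*d}\sup_{|s'-s|\leq C\rho}\sum_{j\leq5}\rho^j|\chi^{(j)}(s')|\ P .$$
Then
\begin{align}
\Big|\int\chi D+\chi'Y\Big|&\lesssim\rho^{-1}\mathcal E(\chi),\label{a1}\\
\Big|\int2\chi Y+\chi'P\Big|&\lesssim\mathcal E(\chi),\label{a2}\\
\Big|\int\chi'(2R-D)\Big|&\lesssim\rho^{-2}\mathcal E(\chi).\label{a3}
\end{align}
Finally, let $\nu$ be a bounded vector which is locally constant on the part of $\Sigma_k$ over an interval, and let $L$ be the image of $\langle w,\nu\rangle ds\wedge d\theta$. For fixed $\rho$, after mollification,
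\begin{equation}\label{a4}
|L''|\lesssim e^{-c_*d}\sup_{|t'-t|\leq C}a(t') .
\end{equation}
\end{theorem}

\pf We treat each connected annulus of classes separately.

\step{Flatness.} Let $\delta(t)$ be the least value, over planes $\Pi$ through $0$, of $\sup dist(x,\Pi)/|x|$ on this annulus in the slab at $t$. There are $T$ and $C$, depending only on $m$, such that
$$\delta(t)\leq\sup_{|t'-t|\leq T}\Big(\tfrac12\delta(t')+Ca(t')e^{-t'}+Ce^{2t'}\Big).$$
Otherwise the height over the best plane, divided by $\delta$, would converge to a harmonic function on a finite cover of $\C\setminus\{0\}$. It extends across the holes by Lemma \ref{disc}, and it is $O(|z|(1+|\log|z||))$. So it is linear, which contradicts the choice of the plane. Iterating, we get $\delta\lesssim\eta e^{-c_*d}$.

\step{The first variation.} Rescale a ball of radius comparable to $\rho|x|$ to unit size, and put $\epsilon=\eta\rho e^{-c_*d}$. As the total curvature is bounded, each class is graphical over some annulus of definite width around this ball. Let $a'\lesssim\epsilon$ be the distance between its sheets there.

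Let $M'$ be any surface which is within $Ca'$ in $C^5$ of the disc given by Lemma \ref{disc}. Use Fermi coordinates $(z,w)$ over $M'$, with $z$ conformal. In these coordinates the metric is within $C\epsilon$ of $|dz|^2+|dw|^2$, and we compute in this flat metric.

If the two Gauss images of a plane are at angles $\vartheta_\pm$ from those of the $z$-plane, then on that plane
$$|\db z|=\sin\tfrac{\vartheta_+}2\sin\tfrac{\vartheta_-}2,\quad|\partial w|=\sin\tfrac{\vartheta_+}2\cos\tfrac{\vartheta_-}2,\quad|\db w|=\cos\tfrac{\vartheta_+}2\sin\tfrac{\vartheta_-}2 .$$
By Lemma \ref{disc}(a), one of the angles is $O(\epsilon)$. So the tilt of $\Sigma_k$ is comparable to $|\nabla w|$, and
\begin{equation}\label{a5}
|\db z|\lesssim\epsilon|\nabla w|,\qquad\int|w|^2+|\nabla w|^2\lesssim a'^2 .
\end{equation}

Subtract from the area integrand the pull-back of the area form of $M'$. Since this form is closed, the first variation is unchanged. Do the same for the flat metric. The difference of the two integrands is $O(\epsilon)$ in $C^3$ and vanishes on the tangent planes of $M'$. Its first derivative there is given by the mean curvature $\mathbf H'$ of $M'$. Hence, for a field $\xi$ which is bounded in $C^3$, the flat first variation satisfies
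\begin{equation}\label{a6}
\Big|\int\dv\xi\Big|\lesssim\epsilon a'+\|\mathbf H'\|_{C^1}.
\end{equation}
If $\xi$ is tangent to $M'$, its flow preserves the tangent planes of $M'$, and we gain a factor $a'$:
\begin{equation}\label{a7}
\Big|\int\dv\xi\Big|\lesssim\epsilon a'^2+a'\|\mathbf H'\|_{C^1}.
\end{equation}

\step{The center surface.} First let $M'$ be the minimal disc. Let $w_{av}(z)$ be the average of $w$ over the fibers, counted with orientation. Take $\xi=\chi(z)\partial_w$ in (\ref{a6}). By (\ref{a5}) and Stokes' theorem, $\int w_{av}\Delta\chi=O(\epsilon a')$. So the normal graph of a fixed radial mollification of $w_{av}$ has mean curvature $O(\epsilon a')$.

Two overlapping minimal discs differ by a function of size $O(a')$ which is harmonic up to $O(\epsilon a')$, and a radial mollifier reproduces harmonic functions. So the two corrected discs differ by $O(\epsilon a')$ in $C^5$. Patching them with a partition of unity, we obtain $M$ with $\|\mathbf H\|_{C^1}\lesssim\epsilon a'$. Here $a'$ is now the largest value over neighboring balls.

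At the scale $|x|$, the annulus $M$ is a multivalued graph over a fixed plane with norm $O(\eta e^{-c_*d})$. After decreasing $c_*$, the Beltrami equation gives $\zeta$.

\step{The identities.} We may now use (\ref{a7}) with $M'=M$, and its right side is $O(\epsilon a'^2)$. The field $\chi w\,\partial_w$ gives (\ref{a1}), since $\nabla s=\mu e_1+O(|\db\zeta|)$. Stokes' theorem for $\chi|w|^2d\theta$ gives (\ref{a2}).

For a horizontal field $Z(z)\partial_z$, the first variation of area minus that of $\int\frac i2dz\wedge d\bar z$ is
$$4\,\mathrm{Re}\int Z_{\bar z}\,\overline{\partial z}\;\overline{\db z}+O\Big(\int|\db z|^2\Big).$$
Take $Z=\chi z$ with $z=e^\zeta$, and use the conformality relation $\partial z\,\partial\bar z=-\partial w\,\partial\bar w$. The main term becomes $-\frac12\int\chi'(|\nabla_1w|^2-|\nabla_2w|^2)$, which gives (\ref{a3}).

In each case we add up the errors with a partition of unity at scale $\rho$. We also use the bound $a'^2\lesssim\int\mu^2|w|^2$ over the neighboring graphical annuli, which follows from (\ref{e8}). Finally, (\ref{a4}) follows from (\ref{a6}), applied to each connected component of $\Sigma_k$.
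\epf

\begin{theorem}\label{uc}
Let $s$ be the distance from an end of a neck. Suppose that a family is defined on each bounded interval $[s_0,S]$ for large $k$, and that $a(s)\approx a(s_0)$ there. For integers $s$ put $\hat a(s)=\lim_k\sup_{[s,s+1]}a/a(s_0)$. Then $\hat a$ does not decay faster than every exponential.
\end{theorem}

\pf Suppose that it does. There are arbitrarily large $s_1$ such that $\hat a(s)\leq\hat a(s_1)e^{-2(s-s_1)}$ for all $s\geq s_1$. By (\ref{e8}), Lemma \ref{disc}(a) and the three-ball inequality,
\begin{equation}\label{a8}
\hat a(s_1+7)\gtrsim\hat a(s_1)^{C_1},
\end{equation}
with constants independent of $s_1$. Put $\tau=C_2\log(1/\hat a(s_1))$, where $C_2$ is large. Then $\tau/s_1\to\infty$. So for large $s_1$ and $k$, Theorem \ref{mono} applies on $[s_1,3S]$ with $\rho=1/\tau$ and with $\eta$ as small as we wish. We orient $\zeta$ so that its real part increases with $s$.

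Put $\phi=\exp\big(2\tau(s+e^{-c_*(s-s_1)})\big)$ and $\psi=\phi'/2\phi$. The measure $R+2\psi Y+\psi^2P$ is nonnegative, being the image of $|\nabla_1w+\psi\mu w|^2$. We integrate it against $\phi$, cut off on $[s_1+1,s_1+2]$ and on $[S,S+1]$. Apply (\ref{a3}) to a primitive of this weight, cut off near $S$ as well, and then use (\ref{a1}) and (\ref{a2}). Up to errors we get
$$\int\phi R=\frac14\int\phi''P,\qquad 2\int\phi\psi Y=-\frac12\int\phi''P .$$
The nonnegative integral thus equals $-\frac14\int\phi(\log\phi)''P$ up to errors. Therefore
$$\int_{s_1+2}^S\phi(\log\phi)''P\lesssim\eta\tau\int_{s_1+2}^Se^{-c_*(s-s_1)}\phi P+\text{cutoff terms}.$$
Since $(\log\phi)''=2\tau c_*^2e^{-c_*(s-s_1)}$, the first term on the right is absorbed for small $\eta$. Divide by $a(s_0)^2$, let $k\to\infty$, and then let $S\to\infty$. The cutoff term at $S$ disappears, and we are left with
$$\phi(s_1+4)\,\hat a(s_1+7)^2\lesssim\tau^C\phi(s_1+3)\,\hat a(s_1)^2 .$$
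As $\phi(s_1+4)\geq e^\tau\phi(s_1+3)$, this contradicts (\ref{a8}) when $C_2>2C_1$ and $s_1$ is large.
\epf

\begin{thebibliography}{CKM}

\bibitem[AA]{AA} W. K. Allard and F. J. Almgren, {\em On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981).

\bibitem[An]{An} M. T. Anderson, {\em Curvature estimates for minimal surfaces in 3-manifolds}, Ann. Sci. \'Ecole Norm. Sup. 18 (1985).

\bibitem[BK]{BK} J. Bernstein and D. Ketover, {\em Orientable minimal submanifolds of low index in the sphere}, arXiv:2609.23873.

\bibitem[BFK]{BFK} D. Burago, S. Ferleger and A. Kononenko, {\em Uniform estimates on the number of collisions in semi-dispersing billiards}, Ann. of Math. 147 (1998).

\bibitem[BS]{BS} R. Buzano and B. Sharp, {\em Qualitative and quantitative estimates for minimal hypersurfaces with bounded index and area}, Trans. Amer. Math. Soc. 370 (2018).

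\bibitem[CLW]{CLW} A. Carlotto, Y. Li and Z. Wang, {\em Morse index characterization of the Veronese projective plane}, arXiv:2610.35820.

\bibitem[Ch]{Ch} S. X. Chang, {\em Two-dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. 1 (1988).

\bibitem[CKM]{CKM} O. Chodosh, D. Ketover and D. Maximo, {\em Minimal hypersurfaces with bounded index}, Invent. Math. 209 (2017).

\bibitem[CS]{CS} H. I. Choi and R. Schoen, {\em The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. 81 (1985).

\bibitem[DSS]{DSS} C. De Lellis, E. Spadaro and L. Spolaor, {\em Regularity theory for 2-dimensional almost minimal currents II: branched center manifold}, Ann. PDE 3 (2017).

\bibitem[ES]{ES} J. Eells and S. Salamon, {\em Twistorial construction of harmonic maps of surfaces into four-manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

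\bibitem[EM]{EM} N. Ejiri and M. Micallef, {\em Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. 1 (2008).

\bibitem[Il]{Il} T. Ilmanen, {\em Singularities of mean curvature flow of surfaces}, preprint, 1995.

\bibitem[KW]{KW} R. Kusner and P. Wang, {\em On the index of minimal 2-tori in the 4-sphere}, arXiv:1803.01615.

\bibitem[LWZ]{LWZ} Y. Li, Y. Wu and J. Zhou, {\em Complete stable minimal surfaces in $\R^4$ are holomorphic}, arXiv:2612.21105.

\bibitem[M1]{M1} M. J. Micallef, {\em Stable minimal surfaces in Euclidean space}, J. Differential Geom. 19 (1984).

\bibitem[M2]{M2} M. J. Micallef, {\em A note on branched stable two-dimensional minimal surfaces}, Proc. Centre Math. Anal. Austral. Nat. Univ. 10 (1986).

\bibitem[MU]{MU} S. Montiel and F. Urbano, {\em Second variation of superminimal surfaces into self-dual Einstein four-manifolds}, Trans. Amer. Math. Soc. 349 (1997).

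\bibitem[Sa]{Sa} A. Savo, {\em Index bounds for minimal hypersurfaces of the sphere}, Indiana Univ. Math. J. 59 (2010).

\bibitem[Sh]{Sh} B. Sharp, {\em Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).

\bibitem[So]{So} A. Song, {\em Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. 172 (2023).

\bibitem[Wh]{Wh} B. White, {\em Lectures on minimal surface theory}, arXiv:1308.3325.

\end{thebibliography}

\end{document}
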